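\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\oa}{{\bar0}}
\newcommand{\ob}{{\bar1}}
\newcommand{\vac}{\mathbf 1}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\sd}{\underline{\dim}\,}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

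\begin{document}
\title{Reduction by Stages for W-Superalgebras and Free Field Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a basic Lie superalgebra $\g$, any level, and any two even nilpotent orbits $\mathbb O_1\subset\overline{\mathbb O}_2$, we prove that the affine $W$-superalgebra of $\mathbb O_1$, completed at a point of $\mathbb O_2$, is the completed tensor product of the $W$-superalgebra of $\mathbb O_2$ with a free field algebra. This gives formal partial and inverse Hamiltonian reductions for all comparable orbits, compatibly with the reduction of modules. We then prove, with no completion, that every positively graded tower of Hamiltonian reductions of the affine vertex superalgebra is a $W$-superalgebra tensored with free fields. In particular, we establish the conjecture of Creutzig, Fasquel, Linshaw and Nakatsuka on successive reductions, and its orthosymplectic and super analogues, at every level. It also follows that affine and finite $W$-superalgebras do not depend on the good grading.
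\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The affine $W$-superalgebra $W^k(\g,f)$ is obtained from the affine vertex superalgebra $V^k(\g)$ by a BRST reduction $H_f$ attached to an even nilpotent element $f$ \cite{FF90,KRW03,KW04}. Its twisted Zhu algebra is the finite $W$-superalgebra \cite{DK06}. Such a reduction can be carried out in many ways, and a basic problem is to compare the results.

For Lie algebras, the finite $W$-algebra depends neither on an isotropic subspace \cite{GG02} nor on a good grading \cite{BG07}. The affine version of the latter fact is in \cite{AKM15}. For basic Lie superalgebras, Chen, Cheng and Suh \cite{CCS26} showed that the two standard finite constructions agree up to a Clifford factor. They also removed the dependence on the isotropic subspace and on the choice among Dynkin gradings. Another Clifford factor appears when one reduces by the even part of $\g$ alone. This is a theorem of Shu and Xiao \cite{SX20}, modelled on Losev's decomposition theorem \cite{Lo10}.

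The comparison is harder for affine $W$-algebras when the reduction is performed in several steps. Two problems have received particular attention.

The first is \emph{reduction by stages}. If $f_1$ lies in the closure of the orbit of $f_2$, one expects $W^k(\g,f_2)$ to be a reduction of $W^k(\g,f_1)$. Conversely, one expects an \emph{inverse reduction}, which realizes $W^k(\g,f_1)$ by $W^k(\g,f_2)$ and free fields. These ideas go back to \cite{MR97,Mo14} and to \cite{Se94,Ad19}, respectively. Genra and Juillard \cite{GJ25} established reduction by stages for pairs with compatible good gradings. In type $A$ at generic level, Butson and Nair \cite{BN25} constructed inverse reductions. Fasquel and Nakatsuka \cite{FN25} constructed partial reductions for all comparable orbits of $\mf{sl}_N$ at generic level, including the statement for modules; see also \cite{FKN24}. We know of no result covering all comparable orbits outside type $A$.

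The second concerns \emph{successive reductions}. Creutzig, Fasquel, Linshaw and Nakatsuka \cite{CFLN24} conjectured that every $W$-algebra of type $A$ is obtained by reducing one Jordan block at a time, and verified this in examples. The conjecture and its orthosymplectic analogue underlie the programme of building all $W$-algebras of classical type from a few universal families \cite{CFLN24,CKL24}.

In this paper we solve the first problem in all types after completion, and the second in its original form.

\subsection{Description of results}
\subsubsection{}
Let $\g$ be a simple Lie algebra or a basic Lie superalgebra, and let $G$ be the simply connected group of $[\g_\oa,\g_\oa]$. The level $k\in\C$ is arbitrary and may be critical. We write $\KL_k$ for the Kazhdan--Lusztig category. A \emph{free field algebra} is a tensor product of $\beta\gamma$-systems and free fermions.

A point $z$ of the Slodowy slice $S_f\subset\g_\oa$ defines a filtration of $W^k(\g,f)$ and of its modules. We denote the completion by $(\,\cdot\,)^\wedge_z$, and omit $z$ when $z=f$. If the generators of a free field algebra $F$ are given weight $\frac12$, then $(W^k(\g,f)\otimes F)^\wedge$ is simply the direct product of the conformal weight spaces.

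\begin{thmA}[Theorem \ref{thm:stages}]
Let $f_1,f_2\in\g_\oa$ be nilpotent with $f_1\in\overline{Gf_2}$, and let $z\in S_{f_1}\cap Gf_2$. There are a free field algebra $F$ on $\sd\g^{f_1}-\sd\g^{f_2}$ generators and an isomorphism
\[
W^k(\g,f_1)^\wedge_z\;\cong\;\bigl(W^k(\g,f_2)\otimes F\bigr)^\wedge
\]
preserving all products $a_{(n)}b$. There are compatible isomorphisms $H_{f_1}(M)^\wedge_z\cong(H_{f_2}(M)\otimes F)^\wedge$, natural in $M\in\KL_k$.
\end{thmA}

Thus $W^k(\g,f_1)$ embeds in $(W^k(\g,f_2)\otimes F)^\wedge$, which is a formal inverse reduction. In the other direction, imposing half of the free fields as constraints recovers $W^k(\g,f_2)^\wedge$. One free fermion is left over when $F$ has an odd number of odd generators; it is the counterpart of the Clifford factor in \cite{CCS26}. In general the constraints cannot come from an algebraic action of a unipotent group; see Remark \ref{rem:need}.

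\subsubsection{}
The completion disappears in the presence of a positive grading. A \emph{tower} is a finite sequence of BRST reductions of $V^k(\g)$ by nilpotent current algebras, each of which leaves the even generators in positive weight. The precise conditions are given in Sections \ref{sec:data} and \ref{sec:towers}. The reductions need not be of Drinfeld--Sokolov type. Every tower has a \emph{base point}, which is a nilpotent element of $\g_\oa$.

\begin{thmB}[Theorem \ref{thm:tower}]
A tower with base point $f$ produces the vertex superalgebra $W^k(\g,f)\otimes F$, where $F$ is a free field algebra.
\end{thmB}

The main applications are collected in the following theorem.

\begin{thmC}[Theorem \ref{thm:iter}, Corollaries \ref{cor:classical}, \ref{cor:gl} and \ref{cor:good}]
The following hold at every level.
\begin{itemize}
\item[(i)] For successive Drinfeld--Sokolov reductions satisfying the positivity condition \eqref{eq:P}, we have $H_{f_r}\cdots H_{f_1}(M)\cong H_{f_1+\dots+f_r}(M)\otimes F$ on $\KL_k$.
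\item[(ii)] For $\mf{sl}_N$, $\mf{gl}(m|n)$ and $\mf{osp}(m|2n)$, reducing the Jordan blocks of $f$ in order of decreasing size gives $W^k(\g,f)$ and the functor $H_f$.
\item[(iii)] If $\g=\mf{gl}(m|n)$ and the orbit of $f_2$ covers that of $f_1$, then a reduction of $W^k(\g,f_1)$ by a single field gives $W^k(\g,f_2)\otimes F$.
\item[(iv)] Affine and finite $W$-superalgebras do not depend on the good grading.
\end{itemize}
\end{thmC}

Part (ii) contains the conjecture of \cite{CFLN24}. Example \ref{ex:fail} shows that positivity cannot be dropped from (i).

\subsubsection{}
The proofs carry the strategy of Losev \cite{Lo10} over to vertex superalgebras. We show that the completion of a vertex superalgebra at a regular point splits as a free field algebra tensored with a canonical factor, which we call the core. We then show that BRST reduction does not change the core, by conjugating the differential to its quadratic part.

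Three ingredients are borrowed. They are the decoupling of free fields \cite{GS88}, the exactness of the variational complex (see \cite{BKV99,DK09}), and the acyclic subalgebra of the BRST complex used in \cite{KW04}. Deformation arguments for localized $W$-algebras of type $A$ appear in \cite{BN25}.

\subsection{Organization}
Section \ref{sec:comp} defines completions and cores, and proves that cores are invariant under BRST reduction. Section \ref{sec:red} compares completed and uncompleted reductions and proves Theorems A and B. Section \ref{sec:app} contains the applications and a counterexample.

\section{Completions of vertex superalgebras}\label{sec:comp}

\subsection{The setup}
We work over $\C$. Spaces are $\Z_2$-graded, vectors and maps are homogeneous for the parity, and $\pm$ denotes a sign whose value is immaterial. The translation operator of a vertex superalgebra $A$ is $\partial$. We call $a_{(n)}$ a creation mode if $n<0$ and an annihilation mode if $n\ge0$.

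A \emph{Hamiltonian} is a diagonalizable operator $D$ on $A$ such that
\[
[D,a_{(n)}]=(Da)_{(n)}-(n+1)a_{(n)}.
\]
Its eigenvalues are called weights, and are assumed to be rational. A graded module carries a diagonalizable operator satisfying the same relation. Its weights may be complex, and are compared by their real parts.

Let $E$ be a finite-dimensional superspace with an even skew-supersymmetric form $\omega$. We write $F(E)$ for the vertex superalgebra freely generated by $E$ with $[u_\lambda v]=\omega(u,v)$. As a space, it is the polynomial superalgebra in the creation modes of $E$. It is a free field algebra when $\omega$ is non-degenerate.

Throughout, $\g$ is a simple Lie algebra or one of
\[
\mf{gl}(m|n),\quad \mf{sl}(m|n)\ (m\ne n),\quad \mf{psl}(n|n),\quad \mf{osp}(m|2n),\quad D(2,1;\alpha),\quad G(3),\quad F(4),
\]
with a non-degenerate even supersymmetric invariant form $(\cdot|\cdot)$. The standard Hamiltonian of $V^k(\g)$ is $L_0$. The category $\KL_k$ consists of the graded $V^k(\g)$-modules that are semisimple over $\g_\oa$ and are unions of finite-dimensional graded $\g[t]$-submodules. An \emph{induced module} is an object $\Ind M^0$ of $\KL_k$ induced from a finite-dimensional graded $\g[t]$-module $M^0$. Every object of $\KL_k$ has a presentation by direct sums of induced modules.

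\subsection{The filtration at a point}
A \emph{point} of $A$ is an even linear functional $\xi$ such that
\[
\xi(\vac)=1,\qquad \xi(a_{(-1)}b)=\xi(a)\xi(b),\qquad \xi(a_{(-2)}b)=0 .
\]
In other words, it is a closed point of the associated variety. For $a\in\ker\xi$ and $n\geq 0$, we give the mode $a_{(-n-1)}$ the \emph{order} $2n+1$. For an $A$-module $M$, let $\F^pM$ be the span of the vectors obtained by applying to $M$ a product of such modes of total order at least $p$. Then $\F^pM=M$ for $p\le0$, and $\F^1A=\ker\xi$. This is a local variant of Li's filtration \cite{Li05}. It is functorial, and $M\mapsto M/\F^pM$ is right exact and commutes with direct sums.

\begin{lem}\label{lem:filt}
For all $n\in\Z$ we have
\begin{equation}\label{eq:filt}
(\F^pA)_{(n)}\F^qM\subset\F^{p+q-2n-2}M .
\end{equation}
\end{lem}

\begin{proof}
We first show that $a_{(n)}\F^qM\subset\F^{q-2n-1}M$ for $a\in\ker\xi$. For $n<0$ this is the definition. For $n\ge0$ we use induction on the number of modes in a monomial of order $q$, the case of no modes being trivial. For a monomial $b_{(-l-1)}v$ we have
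\[
a_{(n)}b_{(-l-1)}v=\pm b_{(-l-1)}a_{(n)}v+\sum_{j=0}^n\tbinom nj(a_{(j)}b)_{(n-j-l-1)}v .
\]
Write $a_{(j)}b$ as an element of $\ker\xi$ plus a multiple of $\vac$. Induction handles the first term and the contributions of $\ker\xi$. The vacuum contributes only when $l=n-j$, and then $v\in\F^{q-2l-1}M\subset\F^{q-2n-1}M$.

Next, $\F^pA$ is spanned by monomials of order at least $p$ applied to $\vac$. The inclusion \eqref{eq:filt} is clear for $\vac$. It follows for all monomials, by induction on their length, from
\[
(b_{(-l-1)}a)_{(n)}=\sum_{j\ge0}\tbinom{l+j}{j}\bigl(b_{(-l-1-j)}a_{(n+j)}\pm a_{(n-l-1-j)}b_{(j)}\bigr). \qedhere
\]
\end{proof}

Hence $\gr A$ is a vertex superalgebra and $\gr M$ is a module over it. Put $E_\xi=\gr^1A$ and $M_\xi=\gr^0M$, and let $[a]\in E_\xi$ be the class of $a-\xi(a)\vac$. In $\gr A$ we have $[u_\lambda v]=\omega(u,v)$ for $u,v\in E_\xi$, where $\omega([a],[b])=\xi(a_{(0)}b)$. The annihilation modes of $E_\xi$ kill $M_\xi$. So there are surjections
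\begin{equation}\label{eq:surj}
F(E_\xi)\to\gr A,\qquad F(E_\xi)\otimes M_\xi\to\gr M .
\end{equation}
We call $A$, respectively $M$, \emph{regular at $\xi$} if $E_\xi$, respectively $M_\xi$, is finite dimensional and the corresponding map is bijective.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(i)] Let $A$ be a universal affine vertex superalgebra or $F(E)$. Every even functional on the generating space extends to a unique point. At this point $A$ and its induced modules are regular, $E_\xi$ is the generating space, and $(\Ind M^0)_\xi=M^0$.
\item[(ii)] The filtration of a tensor product at $\xi\otimes\xi'$ is the tensor product filtration. In particular, tensor products preserve regularity.
\end{itemize}
\end{lem}

\begin{proof}
(i) Define a filtration $\F'$ in the same way as $\F$, using only the shifted generators $a-\xi(a)\vac$, applied to $\vac$ or to $M^0$. The commutator of two such creation modes has order greater than the sum of their orders. By the PBW theorem, $\F'^p$ has a basis of ordered monomials of order at least $p$. The proof of Lemma \ref{lem:filt} applies to $\F'$, because the non-negative products of generators are linear in the generators and $\vac$. Therefore the projection to $A/\F'^1A=\C$ is a point, and $\F'=\F$.

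(ii) The tensor product filtration satisfies \eqref{eq:filt}, so it contains $\F$. The reverse inclusion is clear.
\end{proof}

We write $A^\wedge_\xi=\varprojlim A/\F^pA$, and similarly for modules. The products $a_{(n)}b$ extend by continuity. The result is a \emph{complete vertex superalgebra}. By this we mean a space with a complete separated filtration, equal to $\F^0$, and with products satisfying \eqref{eq:filt}, such that $\bigoplus_{p\in\Z}\F^p/\F^{p+N}$ is a vertex superalgebra for every $N$. The usual identities then hold, with convergent sums. \emph{Complete modules} are defined likewise, and we require $\gr M$ to be generated by $\gr^0M$. Isomorphisms are understood to identify the filtrations.

For even $a\in\F^2$, the derivation $a_{(0)}$ preserves the filtration. A convergent product of operators $\exp(a_{(0)})$ is called an \emph{inner automorphism}. We use only those that converge on every complete module, so they act naturally on all of them.

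\subsection{A Darboux--Weinstein theorem}
Let $\hat A$ be a complete vertex superalgebra with $\gr\hat A=F(E)$, where $E=\gr^1\hat A$. Let $U\subset E$ be a complement to $\ker\omega$.

\begin{lem}\label{lem:poincare}
\begin{itemize}
\item[(i)] If an even map $b\colon U\to F(E)$ satisfies $[b(u)_\lambda v]+[u_\lambda b(v)]=0$, then $b(u)=a_{(0)}u$ for some $a\in F(E)$.
\item[(ii)] If an even map $c_\lambda\colon U\otimes U\to F(E)[\lambda]$ is skew-symmetric in the sense of $\lambda$-brackets and
\[
[u_\lambda c_\mu(v,w)]-(-1)^{|u||v|}[v_\mu c_\lambda(u,w)]=[c_\lambda(u,v)_{\lambda+\mu}w],
\]
then $c_\lambda(u,v)=[b(u)_\lambda v]+[u_\lambda b(v)]$ for some $b$.
\end{itemize}
\end{lem}

\begin{proof}
These statements say that the abelian Lie conformal superalgebra $\C[\partial]U$ has no first or second cohomology with coefficients in $F(E)$. The cohomology is computed by $\Omega/\partial\Omega$, where $\Omega$ is the continuous Chevalley--Eilenberg complex of the annihilation modes of $U$ \cite{BKV99}.

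We have $F(E)=F(\ker\omega)\otimes F(U)$, and the annihilation modes act as the partial derivatives in the creation modes of $U$. So $\Omega$ is $F(\ker\omega)$ tensored with the polynomial de Rham complex in these variables. On the de Rham factor, $\partial$ is the Lie derivative along a linear vector field. It therefore commutes with contraction by the Euler field. This contraction descends to $\Omega/\partial\Omega$, and its commutator with the differential is invertible in positive degrees.
\end{proof}

A \emph{Darboux system} over $U$ is a linear lift $u\mapsto\tilde u\in\F^1\hat A$ such that $[\tilde u_\lambda\tilde v]=\omega(u,v)$.

\begin{thm}\label{thm:darboux}
\begin{itemize}
\item[(i)] A Darboux system over $U$ exists.
\item[(ii)] For a complete module $\hat M$, let $\hat M^\circ$ be the joint kernel of the annihilation modes of the $\tilde u$. Then $\hat M\cong\hat M^\circ\hot F(U)$, naturally in $\hat M$. For $\hat M=\hat A$ this is an isomorphism of complete vertex superalgebras.
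\item[(iii)] The images of any two Darboux systems, over any two complements, are conjugate under an inner automorphism.
\end{itemize}
\end{thm}

\begin{proof}
(i) Take any lift, and put $c_n(u,v)=\tilde u_{(n)}\tilde v-\delta_{n,0}\omega(u,v)\vac$. Suppose that $c_n(u,v)\in\F^{N-2n}$ for all $n\ge0$; this holds for $N=1$. By skew-symmetry and the Jacobi identity, the symbols of the $c_n$ satisfy the hypothesis of Lemma \ref{lem:poincare}(ii). We obtain $b\colon U\to\gr^{N+1}\hat A$. Subtracting a lift of $b(u)$ from $\tilde u$ replaces $N$ by $N+1$. These corrections converge.

(ii) The modes of the $\tilde u$ generate a Weyl--Clifford superalgebra. Let $y_\nu$ run over a basis of the creation modes, and let $\partial_\nu$ be the dual annihilation modes. Consider the normally ordered exponential of $-\sum y_\nu\partial_\nu$. A term whose creation part has order $w$ maps $\F^p$ into $\F^{\max(p,w)}$. So the series converges, and defines a filtered projection onto $\hat M^\circ$. Hence $\gr\hat M^\circ$ is the space of vacuum vectors for $U$ in $\gr\hat M$. By the Stone--von Neumann theorem, the multiplication map $\hat M^\circ\hot F(U)\to\hat M$ is bijective on associated graded spaces. It is therefore an isomorphism. For $\hat M=\hat A$ it preserves products, since the two factors commute.

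(iii) A second complement is the graph of a map $\zeta\colon U\to\ker\omega$. There is a quadratic element $a\in U_{(-1)}\ker\omega$ of $F(E)$ with $a_{(0)}u=\zeta(u)$. On each $\gr^p\hat M$, the operator $a_{(0)}$ replaces a creation mode of $U$ by one of $\ker\omega$, so it is nilpotent. For a lift $\tilde a$, the series $\exp(\tilde a_{(0)})$ therefore converges. It reduces us to two systems over the same $U$.

Suppose that these agree modulo $\F^{N+1}$, where $N\ge1$. The symbol of their difference satisfies the hypothesis of Lemma \ref{lem:poincare}(i), which gives $a\in\gr^{N+2}\hat A$. After applying $\exp(\pm\tilde a_{(0)})$, the systems agree modulo $\F^{N+2}$. The product of these automorphisms converges.
\end{proof}

We call $\hat A^\circ$ and $\hat M^\circ$ the \emph{cores}. If $A$ is regular at $\xi$, we write $A^\circ_\xi$ and $M^\circ_\xi$ for the cores of the completions. By (iii), the algebra $A^\circ_\xi$ and the functor $M\mapsto M_\xi^\circ$ are well defined up to isomorphism. They do not change when $A$ and $M$ are tensored with a free field algebra, since its generators may be added to the Darboux system.

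\subsection{BRST cohomology of completions}
Let $\mf n$ be a finite-dimensional nilpotent Lie superalgebra with structure constants $c_{\alpha\beta}^\gamma$. Let $J_\alpha\in A$ be \emph{constraints}, that is, elements with $[{J_\alpha}_\lambda J_\beta]=\sum c_{\alpha\beta}^\gamma J_\gamma$. Let $F^{\rm ch}$ be the algebra of ghosts $\varphi_\alpha,\varphi^\alpha$, of cohomological degrees $-1,1$. Put $C(M)=M\otimes F^{\rm ch}$ and
\[
Q=\sum(-1)^{|\alpha|}J_\alpha\varphi^\alpha-\tfrac12\sum(-1)^{|\alpha||\gamma|}c_{\alpha\beta}^\gamma\varphi_\gamma\varphi^\alpha\varphi^\beta .
\]
Then $[Q_\lambda Q]=0$, so $d=Q_{(0)}$ is a differential \cite{KRW03}. We write $H^i(M)$ for its cohomology.

Let $\xi$ be a point with $\xi(J_\alpha)=0$ for all $\alpha$, extended by zero on the ghosts. Then $Q\in\F^2$, so $d$ acts on the completion $\hat C(M)$. The $[J_\alpha]$ span an isotropic subspace $I\subset E_\xi$. We call the constraints \emph{transversal at $\xi$} if the $[J_\alpha]$ are linearly independent modulo $\ker\omega$.

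\begin{prop}\label{prop:brst}
Suppose that $A$ and $M$ are regular at $\xi$, and that the constraints are transversal at $\xi$. Then $H^i(\hat C(M))=0$ for $i\ne0$, and taking symbols gives
\[
\gr H^0(\hat C(M))=F(I^\perp/I)\otimes M_\xi .
\]
The core of $H^0(\hat C(A))$ is isomorphic to $A^\circ_\xi$. Compatibly with this, the core of $H^0(\hat C(M))$ is naturally isomorphic to $M^\circ_\xi$.
\end{prop}

\begin{proof}
Choose a complement $U=I\oplus I^*\oplus U'$ to $\ker\omega$, with $I^*$ isotropic and dual to $I$, and $U'$ orthogonal to both. Choose a Darboux system over $U$ in $A^\wedge_\xi$, and let $\tilde J_\alpha$ be its member lifting $[J_\alpha]$. Put $Q_0=\sum(-1)^{|\alpha|}\tilde J_\alpha\varphi^\alpha$ and $d_0=(Q_0)_{(0)}$. By Theorem \ref{thm:darboux},
\[
\hat C(M)=M^\circ_\xi\hot\bigl(F(U')\otimes K\bigr),\qquad K=F(I\oplus I^*)\otimes F^{\rm ch}.
\]
The differential $d_0$ acts only on $K$. There it is the Koszul differential sending $\varphi_\alpha$ to $\tilde J_\alpha$ and $I^*$ isomorphically onto the span of the $\varphi^\alpha$. Its cohomology is $\C$. So all assertions hold for $d_0$. It suffices to conjugate $d$ to $d_0$ by an inner automorphism of $\hat C=\hat C(A)$ of cohomological degree zero that is the identity on associated graded spaces.

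Suppose that $Q\equiv Q_0+q$ modulo $\partial\hat C$, with $q\in\F^N$ of cohomological degree one. This holds for $N=3$. The equation $Q_{(0)}Q=0$ and skew-symmetry give
\[
2d_0q+q_{(0)}q\in\partial\hat C .
\]
The operator $\partial$ is injective on $\gr\hat C$ in non-zero cohomological degrees, and $q_{(0)}q\in\F^{N+1}$. Hence the symbol $\bar q\in\gr^N\hat C$ satisfies $d_0\bar q=\partial c$ for some $c$ of cohomological degree two.

Now $\partial d_0c=0$, so $d_0c=0$. Since $(\gr\hat C,d_0)$ has no cohomology in degrees one and two, we obtain first $c=d_0c'$, and then $\bar q=\partial c'+d_0\bar a$. Lift $\bar a$ to an even element $a\in\F^N$ of cohomological degree zero. We have $a_{(0)}Q_0\equiv-d_0a$ modulo $\partial\F^{N-2}$. Therefore $\exp(a_{(0)})Q\equiv Q_0$ modulo $\partial\hat C+\F^{N+1}$.

Repeat this for all $N$. Both the automorphisms and the total derivatives converge. In the limit, $Q$ is conjugate to $Q_0$ plus a total derivative, whose zero mode vanishes.
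\end{proof}

\begin{rem}\label{rem:equiv}
Say that a Hamiltonian $D$ \emph{fixes} $\xi$ if $\xi\circ D=0$. Suppose that $D$ fixes $\xi$ and that the $J_\alpha$ are homogeneous. Give $\varphi_\alpha$ the weight $\Delta$ of $J_\alpha$, and $\varphi^\alpha$ the weight $1-\Delta$. Then $D$ preserves the filtration, and every subspace, lift and primitive chosen above can be taken homogeneous. So the isomorphisms of Theorem \ref{thm:darboux} and Proposition \ref{prop:brst} can be chosen to commute with $D$.
\end{rem}

\section{Hamiltonian reductions and $W$-superalgebras}\label{sec:red}

\subsection{Conical vertex superalgebras}
Let $D$ be a Hamiltonian of $A$. We call $A$ \emph{conical} if it has finitely many homogeneous elements $y_i$, the even ones of positive weight, with the following properties.
\begin{itemize}
\item[(a)] The ordered monomials in their creation modes, applied to $\vac$, form a basis of $A$.
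\item[(b)] The even $y_i$ take any prescribed values at some point, necessarily unique.
\item[(c)] $A$ is regular at every point $\xi$, and the $[y_i]$ form a basis of $E_\xi$.
\end{itemize}
The \emph{origin} $o$ is the point where all $y_i$ vanish. It is the only point fixed by $D$.

A graded module $M$ is \emph{standard} if it is regular at every point and has finitely many homogeneous elements $m_s$ such that the ordered monomials applied to the $m_s$ form a basis of $M$, and the $m_s$ give a basis of every $M_\xi$. By Lemma \ref{lem:basic}, $V^k(\g)$ is conical and its induced modules are standard.

We make three observations. First, if the symbols of a basis form a basis of $\gr M$, then $\F^pM$ is spanned by the members of order at least $p$. So the weight spaces of a standard module are finite dimensional, and the filtration at $o$ is finite on each of them.

Second, it follows that the $y_i$ may be replaced by any homogeneous lifts of a basis of $E_o$, in any order. Likewise, the $m_s$ may be replaced by any homogeneous lifts of a basis of $M_o$.

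Third, terms of lower weight may be added to the $y_i$ without destroying (a), (b) or (c). For (a) this is triangularity. In both replacements, (b) and (c) follow from (a). Indeed, the new even generators define a closed embedding between affine spaces of equal dimension, and the new classes span $E_\xi$.

\subsection{Reduction data}\label{sec:data}
Let $A$ be conical for $D$, and let $D'$ be a second Hamiltonian commuting with $D$. A \emph{reduction datum} for $(D,D')$ consists of constraints $J_\alpha$ and $D$-homogeneous elements $y_j\in\ker o$ satisfying the following conditions.
\begin{itemize}
\item[(R1)] Each $J_\alpha$ is a sum of terms of $D$-weight at most $1$. The terms of weight $1$, together with the $y_j$, give a basis of $E_o$.
\item[(R2)] The $J_\alpha$ and $y_j$ are $D'$-homogeneous. The $J_\alpha$ have $D'$-weight less than $1$, and the even $y_j$ have positive $D'$-weight.
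\item[(R3)] The constraints are transversal at the point $\xi_0$ where all $J_\alpha$ and $y_j$ vanish.
\end{itemize}
We allow $\mf n=0$, which just changes the Hamiltonian. Let $Y$ be the set of points where the $J_\alpha$ vanish. It is an affine space whose coordinates are the even $y_j$, and $D'$ contracts it to $\xi_0$. A point $\xi\in Y$ kills the coboundaries of $C(A)$, so it induces a point $\bar\xi$ of $H^0(A)$.

\begin{prop}\label{prop:step}
Fix a reduction datum. Let $M$ be a standard module that is also graded by $D'$, the two gradings commuting.
\begin{itemize}
\item[(i)] $H^i(M)=0$ for $i\neq0$. The algebra $H^0(A)$ is conical for $D'$, and $H^0(M)$ is standard. The origin is $\bar\xi_0$, and its space $E_o$ is the space $I^\perp/I$ formed at $\xi_0$.
\item[(ii)] For every $\xi\in Y$ there are compatible isomorphisms $H^0(A)^\circ_{\bar\xi}\cong A^\circ_\xi$ and $H^0(M)^\circ_{\bar\xi}\cong M^\circ_\xi$, natural in $M$.
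\item[(iii)] Every point of $H^0(A)$ is of the form $\bar\xi$. If it is fixed by a Hamiltonian for which the $J_\alpha$ and $y_j$ are homogeneous, then $\xi$ can be chosen fixed too.
\end{itemize}
\end{prop}

\begin{proof}
Write $C=C(M)$, and choose the $m_s$ homogeneous for both Hamiltonians.

\emph{Step 1: a smaller complex.} Put $\hat J_\alpha=d\varphi_\alpha$. This is $J_\alpha$ plus an element bilinear in the ghosts. The creation modes of the $\varphi_\alpha$ and $\hat J_\alpha$ span a differential Lie superalgebra $\mf p$, which is acyclic. Hence the enveloping algebra $\mathcal U(\mf p)$ has cohomology $\C$ \cite[Lemma 3.2 and Section 4]{KW04}.

Consider the vectors $uc$, where $u$ is an ordered monomial in $\mf p$, and $c$ is an ordered monomial in the creation modes of the $y_j$ and $\varphi^\alpha$ applied to some $m_s$. They form a basis of $C$. Indeed, filter $C$ by the $D$-weight of the factor $M$. By (R1), their leading terms are the products of a monomial basis of $M$ with a monomial basis of $F^{\rm ch}$. Thus the quotient complex $\bar C=C/\mf pC$ has the vectors $c$ as a basis.

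Extend $D$ to $C$ by giving $\varphi_\alpha$ weight $1$ and $\varphi^\alpha$ weight $0$. Then $D$ is bounded below, and $d$ does not raise it. By the same triangularity, $C_{\le r}$ is spanned by the $uc$ of top weight at most $r$. Every $u\ne1$ has positive top weight. It follows that the subcomplexes $\mathcal U(\mf p)C_{\le r}$ form an exhaustive filtration, bounded below, whose quotients are the tensor products of $\mathcal U(\mf p)$ with the corresponding quotients for $\bar C$. By the K\"unneth formula, $C\to\bar C$ is a quasi-isomorphism.

\emph{Step 2: the point $\xi_0$.} From now on we use the grading by $D'$, which $d$ preserves. By (R2), each weight space $\bar C_\Delta$ is finite dimensional. The symbols at $\xi_0$ of the $uc$ form a basis of $\gr C$. So the induced filtration of $\bar C_\Delta$ is finite, and we get maps
\[
C_\Delta\to\hat C_\Delta\to\bar C_\Delta .
\]
On associated graded spaces, the second map is the quotient by the acyclic complex of variables formed by the creation modes of $\varphi_\alpha$ and $[J_\alpha]$. It is therefore a quasi-isomorphism. By Step 1, so is the first map.

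Proposition \ref{prop:brst} now gives the vanishing in (i). It also shows that $H^0(M)$ has a filtration, finite in each weight, with associated graded $F(I^\perp/I)\otimes M_{\xi_0}$. Choose homogeneous cocycles $w_i\in C(A)$ lifting a basis of $I^\perp/I$, and $m'_s\in C$ lifting a basis of $M_{\xi_0}$. The ordered monomials in the $w_i$ then give bases of $H^0(A)$ and $H^0(M)$. The even $w_i$ have positive weight, because $E_{\xi_0}/I$ is spanned by the $[y_j]$.

\emph{Step 3: the other points.} Consider three conditions on $\xi\in Y$:
\begin{itemize}
\item the constraints are transversal at $\xi$;
\item the $[w_i]$ are linearly independent in $E_\xi/I$;
\item the $m'_s$ give a basis of $M_\xi$.
\end{itemize}
Each is a maximal rank condition on a matrix that is polynomial in $\xi$. Each is invariant under the flow of $D'$ and holds at $\xi_0$. So all three hold on the whole of $Y$. The $[w_i]$ are cocycles, so by counting dimensions they form a basis of $I^\perp/I$ at every $\xi\in Y$.

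Filter $H^0(M)$ at $\bar\xi$, and complete $C$ at $\xi$. The natural map $H^0(M)\to H^0(\hat C)$ is filtered by \eqref{eq:filt}. With \eqref{eq:surj}, it gives
\[
F(E_{\bar\xi})\otimes H^0(M)_{\bar\xi}\twoheadrightarrow\gr H^0(M)\to F(I^\perp/I)\otimes M_\xi .
\]
The $[w_i]$ span $E_{\bar\xi}$ and the $m'_s$ span $H^0(M)_{\bar\xi}$, and both families map to bases. Hence both arrows are bijective. Thus $H^0(M)$ is regular at $\bar\xi$, and $H^0(M)^\wedge_{\bar\xi}\cong H^0(\hat C)$. Now (ii) follows from Proposition \ref{prop:brst}.

Finally, the even $w_i$ are polynomial functions on $Y$ with independent differentials at $\xi_0$. Choose a coordinate subspace $\Sigma\subset Y$ on which these differentials form a basis. The $w_i$ then define a graded map from $\Sigma$ to a positively graded affine space, with invertible differential at $\xi_0$. Such a map is an isomorphism. So $\xi\mapsto\bar\xi$ is a bijection from $\Sigma$ onto the set of points of $H^0(A)$. This proves (iii) and completes the proof of (i).
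\end{proof}

\subsection{Drinfeld--Sokolov reduction}
Let $\mf a\subset\g$ be a subalgebra on which $(\cdot|\cdot)$ is non-degenerate. A \emph{good pair} in $\mf a$ consists of even elements $x,f\in\mf a$ with $[x,f]=-f$, subject to two conditions. The operator $\ad x$ is diagonalizable on $\g$ with eigenvalues in $\frac12\Z$. The map $\ad f\colon\mf a_j\to\mf a_{j-1}$ between eigenspaces is injective for $j\ge\frac12$ and surjective for $j\le\frac12$. By a good grading we mean one given by such an $x$, as in \cite{KW04}.

Suppose that $A$ contains currents $\hat a$, $a\in\mf a$, at some level. Let $F^{\rm ne}$ be generated by fields $\Phi_a$, $a\in\mf a_{1/2}$, of weight $\frac12$, with $[{\Phi_a}_\lambda\Phi_b]=(f|[a,b])$. Put $\Phi_a=0$ in the other degrees. The elements
\[
J_a=\hat a+(f|a)\vac+\Phi_a,\qquad a\in\mf a_{>0},
\]
are constraints in $A\otimes F^{\rm ne}$. The \emph{Drinfeld--Sokolov reduction} is $H_f(M)=H^0(M\otimes F^{\rm ne})$.

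If $b\in\mf a$ commutes with $x$ and $f$, then $\hat b$ plus suitable bilinears in the ghosts and in the $\Phi_a$ is a cocycle. These cocycles are again currents \cite[Theorem 2.1]{KW04}, and we denote them by $\hat b$ as well.

\begin{lem}\label{lem:DS}
Let $A$ be conical for $D$. Suppose that the currents have weight $1$ and are linearly independent in $E_o$. Suppose also that $D'=D-\hat x_{(0)}$ is a Hamiltonian that is positive on the even part of $E_o/\mf a$. Then the $J_a$ belong to a reduction datum on $A\otimes F^{\rm ne}$, and as graded spaces
\[
E_o(H_f(A))\cong E_o(A)/\mf a\oplus\mf a^f .
\]
The currents that survive the reduction are linearly independent in this space.
\end{lem}

\begin{proof}
Let the $y_j$ consist of the $\hat b$ with $b\in\mf a_{\le0}$, the $\Phi_a$, and homogeneous lifts of a basis of $E_o/\mf a$. Conditions (R1) and (R2) are clear. At $\xi_0$ we have $\omega([J_a],[\hat b])=-(f|[a,b])$ for $b\in\mf a$. So (R3) follows from the injectivity of $\ad f$ on $\mf a_{>0}$.

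The space $I^\perp/I$ is the kernel of the surjection $E_o(A)/\mf a\oplus\mf a_{\le1/2}\to(\mf a_{>0})^*$ given by $\omega$. The sequence $0\to\mf a^f\to\mf a_{\le1/2}\to\mf a_{<0}\to0$ defined by $\ad f$ is exact, which gives the formula. The class of a surviving current $\hat b$ is $b\in\mf a_0$, which gives the last claim.
\end{proof}

For $\mf a=\g$ and $A=V^k(\g)$ we obtain $W^k(\g,x,f)$. We write $W^k(\g,f)$ when $(e,x,f)$ is an $\mf{sl}_2$-triple, normalized by $[x,e]=e$. Its generators correspond to a basis of $\g^f$ and have weight at least $1$. Since $\omega$ pairs weights that add up to $1$, it vanishes at the origin. Therefore
\begin{equation}\label{eq:core}
W^k(\g,f)^\circ_o=W^k(\g,f)^\wedge_o .
\end{equation}
We identify $z\in\g_\oa$ with the point $a\mapsto-(z|a)$ of $V^k(\g)$. If $z\in S_f=f+\g_\oa^e$, then this point, extended by zero on the $\Phi_a$, kills the constraints. It thus defines a point of $W^k(\g,f)$, again denoted by $z$. The point $f$ is the origin.

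\begin{lem}\label{lem:right}
The functor $H_f$ is right exact on graded modules over the currents that are unions of finite-dimensional graded $\mf a[t]$-submodules on which $x$ is diagonalizable.
\end{lem}

\begin{proof}
It suffices to show that $H^i(N\otimes F^{\rm ne})=0$ for $i>0$ and every such module $N$. Cohomology commutes with unions, so we may assume that $N$ has weights in $c+\Z_{\ge0}$. Put $N_0=N$ and $N_{p+1}=\ker(\Ind N_p\to N_p)$. Then $N_p$ has weights at least $c+p$.

Each $\Ind N_p$ is a union of standard modules, so its cohomology is concentrated in degree zero by Proposition \ref{prop:step}. Hence the connecting maps from the cohomology of $N_p$ in degree $i+p$ to that of $N_{p+1}$ in degree $i+p+1$ are injective. They do not raise the $D$-weight of a representative, with $D$ extended as in Step 1 above. So every class maps to zero for large $p$.
\end{proof}

\subsection{Comparable orbits}
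If $f_1\in\overline{Gf_2}$, then $S_{f_1}$ meets $Gf_2$, because $GS_{f_1}$ is a neighbourhood of $f_1$.

\begin{thm}\label{thm:stages}
Let $z\in S_{f_1}\cap Gf_2$, where $f_1$ and $f_2$ are nilpotent. There is a free field algebra $F(U)$ with $\sd U=\sd\g^{f_1}-\sd\g^{f_2}$ such that
\[
W^k(\g,f_1)^\wedge_z\cong\bigl(W^k(\g,f_2)\otimes F(U)\bigr)^\wedge_o .
\]
There are compatible isomorphisms $H_{f_1}(M)^\wedge_z\cong(H_{f_2}(M)\otimes F(U))^\wedge_o$, natural in $M\in\KL_k$. The algebra $W^k(\g,f_1)$ embeds in its completion.
\end{thm}

\begin{proof}
Let $M$ be induced. An element of $G$ carrying $z$ to $f_2$ acts compatibly on $V^k(\g)$ and on $M$. Applying Proposition \ref{prop:step}(ii) twice, and then \eqref{eq:core}, we get natural isomorphisms
\[
H_{f_1}(M)^\circ_z\cong M^\circ_z\cong M^\circ_{f_2}\cong H_{f_2}(M)^\circ_o=H_{f_2}(M)^\wedge_o .
\]
They are compatible with the corresponding isomorphisms of algebras. Theorem \ref{thm:darboux}(ii) now gives the isomorphisms of the theorem for the algebras and for induced modules. Comparing the spaces $\gr^1$ gives $\sd U$.

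In particular, for every $p$ the two functors
\[
M\mapsto H_{f_1}(M)/\F^p\qquad\text{and}\qquad M\mapsto(H_{f_2}(M)\otimes F(U))/\F^p
\]
agree on induced modules, compatibly with all modes. Both are right exact by Lemma \ref{lem:right}, and both commute with direct sums. So they agree on $\KL_k$, and we pass to the limit over $p$.

Finally, $W^k(\g,f_1)$ has a monomial basis whose symbols at $z$ are linearly independent. Hence its filtration is separated.
\end{proof}

Thus $N\mapsto N^\circ_z$ is a partial reduction functor, defined on all $W^k(\g,f_1)$-modules. For finitely generated $M\in\KL_k$, it sends $H_{f_1}(M)$ to the product of the weight spaces of $H_{f_2}(M)$.

It also has a BRST form. The Darboux fields of a maximal isotropic subspace of $U$ are commuting constraints in $W^k(\g,f_1)^\wedge_z$. Their BRST cohomology is $W^k(\g,f_2)^\wedge_o$ if $\dim U_\ob$ is even, and its completed tensor product with one free fermion otherwise.

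\begin{rem}\label{rem:need}
Let $\g$ be a Lie algebra of type $D$ or $E$, with $f_1$ subregular and $f_2$ principal. A Hamiltonian action of a unipotent group on $S_{f_1}$ preserves the nilpotent part of $S_{f_1}$. This is a Kleinian surface for a non-cyclic group, and it has no non-trivial action of the additive group \cite{FZ05}. So the constraints above cannot be chosen to integrate to an algebraic action of a unipotent group.
\end{rem}

\subsection{Towers of reductions}\label{sec:towers}
Let $x^0=0,x^1,\dots,x^r$ be commuting elements of $\g_\oa$ that are $\ad$-diagonalizable with rational eigenvalues. Put $D_i=L_0-x^i_{(0)}$. A \emph{tower} is a sequence
\[
A_0=V^k(\g),\qquad A_i=H^0(A_{i-1}\otimes F_i)\quad(1\le i\le r).
\]
Here $F_i$ is a free field algebra whose generators are homogeneous for commuting Hamiltonians $D_{i-1},\dots,D_r$, and which is conical for $D_{i-1}$. The $i$-th reduction is given by a reduction datum for $(D_{i-1},D_i)$ whose members are homogeneous for $D_i,\dots,D_r$. By Proposition \ref{prop:step}, $A_i$ is conical for $D_i$, and it inherits the later Hamiltonians. An induced module $M$ gives standard modules $M_i$ in the same way.

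Suppose that, for each $i$, we are given a point $\eta_i$ of $A_{i-1}\otimes F_i$ that is fixed by $D_r$ and kills the $i$-th constraints. Suppose also that $\eta_{i+1}$ restricts to $\bar\eta_i$ on $A_i$. Then $\bar\eta_r$ is the origin of $A_r$. We call the restriction $f\in\g_\oa$ of $\eta_1$ to $V^k(\g)$ a \emph{base point}. Base points exist, by Proposition \ref{prop:step}(iii) applied from the origin of $A_r$ downwards. A base point satisfies $[x^r,f]=-f$, so it is nilpotent.

\begin{thm}\label{thm:tower}
Let $f$ be a base point of a tower. There are a free field algebra $F(U)$ and an isomorphism of vertex superalgebras
\[
A_r\cong W^k(\g,f)\otimes F(U)
\]
commuting with $D_r$. There are compatible isomorphisms $M_r\cong H_f(M)\otimes F(U)$, natural in the induced module $M$. Moreover, $E_o(A_r)\cong\g^f\oplus U$.
\end{thm}

\begin{proof}
By the graded Jacobson--Morozov theorem, there is a triple $(e,x,f)$ with $[x^r,e]=e$ and $[x^r,x]=0$. The constraints defining $W^k(\g,f)$ are then homogeneous for $D_r$. Proposition \ref{prop:step}(ii), applied at each step, and \eqref{eq:core} give
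\[
(M_r)^\circ_o\cong M^\circ_f\cong H_f(M)^\wedge_o .
\]
By Theorem \ref{thm:darboux}(ii), we obtain
\[
(A_r)^\wedge_o\cong(W^k(\g,f)\otimes F(U))^\wedge_o,\qquad (M_r)^\wedge_o\cong(H_f(M)\otimes F(U))^\wedge_o .
\]
All the points involved are fixed by $D_r$. By Remark \ref{rem:equiv}, we may take these isomorphisms to commute with $D_r$.

In particular, $E_o(A_r)\cong\g^f\oplus U$ as graded spaces. So the even generators of $W^k(\g,f)\otimes F(U)$ have positive $D_r$-weight, like those of $A_r$. On both sides, the filtration is therefore finite on each $D_r$-weight space. Hence the uncompleted algebras and modules are the spans of the $D_r$-eigenvectors in their completions, and the isomorphisms restrict to them.
\end{proof}

\section{Applications and Examples}\label{sec:app}

\subsection{Successive reductions}
Let $\mf a_1\supset\dots\supset\mf a_r$ be subalgebras of $\g$ on which the form is non-degenerate. Let $(x_i,f_i)$ be a good pair in $\mf a_i$, and assume that $\mf a_{i+1}$ commutes with $x_i$ and $f_i$. Then $H_{f_r}\cdots H_{f_1}$ is defined, the $i$-th reduction being taken with respect to $\mf a_i$. Put
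\[
Z_0=\g,\qquad Z_i=Z_{i-1}/\mf a_i\oplus\mf a_i^{f_i},
\]
where $\mf a_{i+1}$ is regarded as a subspace of the second summand of $Z_i$. Every $x_j$ acts on these spaces. Our positivity condition is that, for all $i$,
\begin{equation}\label{eq:P}
x_1+\dots+x_i\ \text{ has eigenvalues less than $1$ on }\ (Z_{i-1}/\mf a_i)_\oa .
\end{equation}

\begin{thm}\label{thm:iter}
Assume \eqref{eq:P}, and put $f=f_1+\dots+f_r$. Then
\[
H_{f_r}\cdots H_{f_1}(V^k(\g))\cong W^k(\g,f)\otimes F(U),\qquad \sd U=\sd Z_r-\sd\g^f .
\]
Compatibly, $H_{f_r}\cdots H_{f_1}(M)\cong H_f(M)\otimes F(U)$, naturally in $M\in\KL_k$.
\end{thm}

\begin{proof}
Put $x^i=x_1+\dots+x_i$. By Lemma \ref{lem:DS} and induction, these reductions form a tower with $E_o(A_i)\cong Z_i$, on which $D_i$ acts as $1-x^i$.

Extend the point $f$ of $V^k(\g)$ by zero on all the fields $\Phi_a$. At each stage, a current $\hat a$ then takes the value $-(f|a)$. Let $a\in(\mf a_i)_{>0}$. If $j>i$, then $(f_j|a)=0$ because $f_j$ has $x_i$-degree zero. If $j<i$, then $(f_j|a)=0$ because $a$ has $x_j$-degree zero. So all the constraints vanish. Since $[x^r,f]=-f$, the element $f$ is a base point.

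Theorem \ref{thm:tower} gives the result for the algebra and for induced modules. By Lemma \ref{lem:right} and induction on $i$, each functor $H_{f_i}\cdots H_{f_1}$ is right exact on $\KL_k$. Indeed, its values are quotients of direct sums of standard modules, so that lemma applies to them at the next step. All these functors commute with direct sums, so the isomorphism extends to $\KL_k$.
\end{proof}

\begin{ex}
For $r=1$ and $\mf a_1=\g_\oa$, condition \eqref{eq:P} is vacuous. So the reduction of $V^k(\g)$ by its even part is $W^k(\g,f)$ tensored with $\dim\g_\ob-\dim\g_\ob^f$ free fermions. This is the affine form of the theorem of \cite{SX20}.
\end{ex}

Now let $\g$ be $\mf{gl}(\V)$ or $\mf{osp}(\V)$, or $\mf{sl}(\V)$ with $\V$ purely even. Let $(e,x,f)$ be an $\mf{sl}_2$-triple in $\g_\oa$. Write $\V=\V_1\oplus\dots\oplus\V_r$ as a sum of submodules for the triple, orthogonal in the case of $\mf{osp}$. We assume that all Jordan blocks of $f$ on $\V_i$ have the same size $\lambda_i$, and that $\lambda_1\ge\dots\ge\lambda_r$. Let $\mf a_i$ be the algebra of the same type on $\V_i\oplus\dots\oplus\V_r$. Let $x_i$ and $f_i$ be the restrictions of $x$ and $f$ to $\V_i$, extended by zero.

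\begin{cor}\label{cor:classical}
At every level, $H_{f_r}\cdots H_{f_1}(V^k(\g))\cong W^k(\g,f)$, and $H_{f_r}\cdots H_{f_1}\cong H_f$ on $\KL_k$.
\end{cor}

\begin{proof}
The space $Z_i$ is the sum of $\mf a_{i+1}$ and the spaces $\mf a_j^{f_j}/\mf a_{j+1}$ with $j\le i$, where $\mf a_{r+1}=0$. The latter have two kinds of elements. The first kind is block diagonal; there $x_j$ is non-positive and the other $x_l$ vanish. The second kind consists of maps between $\V_j$ and $\V_l$ with $l>j$. There $x_j$ acts by $-(\lambda_j-1)/2$, the eigenvalues of $x_l$ are at most $(\lambda_l-1)/2$, and the remaining elements act by zero.

Hence $x_1+\dots+x_i$ is non-positive on $Z_i$. So \eqref{eq:P} holds, and all weights of $E_o(A_r)$ are at least $1$. The form on $U$ pairs weights adding up to $1$, so $U=0$.
\end{proof}

For $\g=\mf{sl}_N$, with each $\V_i$ a single Jordan block, this is the conjecture of \cite{CFLN24}. The next example shows that the order of the blocks matters.

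\begin{ex}\label{ex:fail}
Let $\g=\mf{sl}_6$. Let $f_1$ have one Jordan block $b_+\mapsto b_-$ of size two. Let $f_2$ be the principal nilpotent $v_1\mapsto v_2\mapsto v_3\mapsto v_4$ of the complementary $\mf{sl}_4$. We use three results of Arakawa \cite{Ar15} for simple Lie algebras, where $X$ denotes the associated variety.
\begin{itemize}
\item The functor $H_f$ is exact on $\KL_k$.
\item For finitely generated $M$ we have $X_{H_f(M)}=X_M\cap S_f$, and $H_f(M)\neq0$ if and only if $f\in X_M$.
\item The simple quotient $L$ of $V^k(\mf{sl}_6)$ at $k=-6+\frac73$ has $X_L=\{z\mid z^3=0\}$.
\end{itemize}
Since $f_1+f_2$ has a block of size four, $H_{f_1+f_2}(L)=0$.

Let $z$ be the sum of $f_1+f_2$ and the maps $v_1\mapsto b_+$ and $b_-\mapsto-v_4$. Then $z\in S_{f_1}$ and $z^3=0$, so $z$ is a point of $B=H_{f_1}(L)$. Let $B'\subset B$ be the subalgebra generated by the $\mf{sl}_4$-currents. The point $z$ restricts to $f_2$ on $B'$, so $H_{f_2}(B')\ne0$. By exactness, $H_{f_2}H_{f_1}(L)\neq0$. Thus the functors $H_{f_2}H_{f_1}$ and $H_{f_1+f_2}(\,\cdot\,)\otimes F$ are not isomorphic for any $F$.
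\end{ex}

\subsection{Partial reductions for $\mf{gl}(m|n)$}
Let $\g=\mf{gl}(\V)$. Decompose $\V=\bigoplus_a\V_a$ into irreducible modules for a triple $(e,x,f)$, each of pure parity, with $\dim\V_a=\lambda_a$.

Fix two blocks $i\ne j$ of the same parity with $\lambda_i\ge\lambda_j$. Assume that no block of this parity has size strictly between $\lambda_j$ and $\lambda_i$. Let $f'$ be a nilpotent element whose Jordan type is obtained by replacing $(\lambda_i,\lambda_j)$ with $(\lambda_i+1,\lambda_j-1)$. Every covering relation of the closure order arises in this way.

Choose the generators of $W^k(\g,f)$ homogeneous for the projections $\pi_a$ onto the blocks. Those of type $\Hom(\V_b,\V_a)$ have the weights
\[
1+\tfrac12|\lambda_a-\lambda_b|+s,\qquad s\in\Z,\quad 0\le s<\min(\lambda_a,\lambda_b).
\]
Put $\delta=\frac12(\lambda_i-\lambda_j)$, and let $w$ be the generator of type $\Hom(\V_j,\V_i)$ of weight $1+\delta$.

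\begin{cor}\label{cor:gl}
We have $[w_\lambda w]=0$. At every level, the BRST cohomology of $W^k(\g,f)$ for the single constraint $w-\vac$ is $W^k(\g,f')\otimes F(U)$, where $\sd U=\sd\g^f-\sd\g^{f'}-(2|0)$.
\end{cor}

\begin{proof}
For rational numbers $c_a$, let $D_c$ be the Hamiltonian defined by $x+\sum c_a\pi_a$. It lowers the weights of type $\Hom(\V_b,\V_a)$ by $c_a-c_b$.

First take $c_a=\lambda_a/2$. Then all generators have weight at least $1$, and $w$ has weight $1$. For $n\ge0$, the element $w_{(n)}w$ has weight at most $1$ and $\pi_i$-degree $2$. No generator has this degree, so $w_{(n)}w=0$.

Next define $c'$ by $c'_i=\frac12$ and $c'_j=-\frac12-\delta$. Put $c'_a=-\delta$ for the other blocks of this parity with $\lambda_a<\lambda_i$, and $c'_a=0$ for all remaining blocks. Then $w$ has $D_{c'}$-weight zero. For any pair of blocks of equal parity other than $\{i,j\}$, our assumption gives
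\[
|c'_a-c'_b|\le\tfrac12+\tfrac12|\lambda_a-\lambda_b| .
\]
So every even generator other than $w$ has positive $D_{c'}$-weight.

Let $g\colon\V_i\to\V_j$ be a map commuting with $e$ and sending a lowest weight vector to a lowest weight vector. Put $z=f+g\in S_f$. This point is fixed by $D_{c'}$. On $\V_i\oplus\V_j$, the element $x+\sum c'_a\pi_a$ has $\lambda_i+1$ distinct eigenvalues, so $z^{\lambda_i+1}=0$ there. In suitable weight bases, $f$ and $g$ have non-negative entries and $gf^{\lambda_i-1}\ne0$, so $z^{\lambda_i}\ne0$ there. Also $z$ has rank at least that of $f$. Hence $z$ is conjugate to $f'$.

By Proposition \ref{prop:step}(ii), the radical of $\omega$ at the point $z$ of $W^k(\g,f)$ has dimension $\dim\g^z<\dim\g^f$. So $z$ is not the origin. Being fixed by $D_{c'}$, it kills all generators except $w$. Rescale $g$ so that $w$ takes the value $1$ at $z$. Then $\omega([\hat\pi_i],[w])=1$, so the constraint is transversal.

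We have obtained a tower with three steps: the reduction $H_f$, the change of Hamiltonian to $D_c$, and the reduction by $w-\vac$ for $(D_c,D_{c'})$. It has base point $z$, and Theorem \ref{thm:tower} applies.
\end{proof}

\subsection{Good gradings and finite $W$-superalgebras}
For a Hamiltonian $D$ on $A$, put
\[
a_{[n]}b=\operatorname{Res}_s s^nY((1+s)^Da,s)b .
\]
The twisted Zhu algebra is $A/A_{[-2]}A$ with the product $a_{[-1]}b$. By \cite{DK06} and its appendix, the twisted Zhu algebra of $W^k(\g,x,f)$ is the finite $W$-superalgebra $\mathcal W(\g,x,f)$ in the sense of Gan and Ginzburg, for the zero isotropic subspace.

By \cite[Theorems A and B]{CCS26}, any other isotropic subspace gives the same algebra. Moreover, Premet's version of the finite $W$-superalgebra is $\mathcal W(\g,x,f)$ when $\dim\g_{1/2}$ is even, and is its tensor product with a rank one Clifford algebra otherwise.

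\begin{cor}\label{cor:good}
The vertex superalgebra $W^k(\g,x,f)$, the functor $H_f$ on $\KL_k$, and both versions of the finite $W$-superalgebra are independent of the good grading.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:iter} with $r=1$ and $\mf a_1=\g$. Then $Z_1=\g^f$ and $U=0$, which gives the first two claims.

Let $D$ be the Dynkin Hamiltonian of $W^k(\g,f)$. By Theorem \ref{thm:tower}, the isomorphism carries the Hamiltonian of $W^k(\g,x,f)$ to $D+J_{(0)}$. Here $J$ is the current of an even element centralizing the triple. Consider Li's operator \cite{Li97}
\[
\Psi=\exp\Bigl(\sum_{n\ge1}\tfrac{(-1)^{n-1}}{n}J_{(n)}\Bigr).
\]
The commutator formula gives
\[
\Psi Y(a,s)\Psi^{-1}=Y\Bigl((1+s)^{J_{(0)}}\exp\Bigl(\sum_{n\ge1}\tfrac{(-1)^{n-1}}{n}(1+s)^{-n}J_{(n)}\Bigr)a,s\Bigr).
\]
Since $J_{(n)}$ lowers $D$ by $n$, it follows that
\[
\Psi Y((1+s)^Da,s)b=Y((1+s)^{D+J_{(0)}}\Psi a,s)\Psi b .
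\]
So $\Psi$ identifies the two twisted Zhu algebras. Finally, $\dim\g_{1/2}\equiv\dim\g-\dim\g^f$ modulo $2$. Hence the Clifford factor is also independent of the grading.
\end{proof}

\end{document}
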